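\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bb}{b_1^{(2)}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\title{Groups with positive first $L^2$-Betti number \\ and their subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that $k$ random elements of a finitely generated group $G$ with positive first $L^2$-Betti number generate a subgroup of infinite index. If $G$ has no nontrivial finite normal subgroup, the first $L^2$-Betti number of this subgroup tends to $k-1$, the value for a free group. The group $G$ may be simple, torsion, or infinitely presented. It follows that every countable group with positive first $L^2$-Betti number has continuum many subgroups whose first $L^2$-Betti number is infinite, so it is neither Noetherian nor a Tarski monster. We also deduce that a finitely generated torsion $p$-group with positive first $L^2$-Betti number is never LERF, and acts primitively on an infinite set.
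\end{abstract}

\section{Introduction}

The first $L^2$-Betti number of a countable group $G$ is the von Neumann dimension
\begin{equation}
\bb(G) := \dim_G H^1(G,\ell^2G),
\end{equation}
see \cite{Lu} and \cite{PT}. Here $H^1$ is the space of \textbf{cocycles}, that is, of maps $c\colon G\to\ell^2G$ with $c(gh)=c(g)+gc(h)$, modulo the coboundaries $g\mapsto g\xi-\xi$. The coboundaries are exactly the bounded cocycles. Let $d(G)$ be the least number of generators of $G$. For an infinite finitely generated $G$ we have $\bb(G)\leq d(G)-1$, and $\bb(U)=[G:U]\bb(G)$ whenever $U$ has finite index. Thus $\bb(G)$ bounds the rank gradient of $G$ from below.

When these invariants are positive, one expects the subgroups of $G$ to resemble those of a free group. Shusterman \cite{Sh} confirmed this for LERF groups with positive rank gradient, extending to them a theorem of Olshanskii \cite{Ol} on generating subgroups of infinite index. Azuelos and Gaboriau \cite{AG} showed that the subgroups of infinite index in a finitely generated LERF group with $\bb>0$ form a perfect set. These arguments, like those of \cite{EM}, draw on a supply of finite index subgroups. Other approaches produce free subgroups. Random subgroups of nonelementary hyperbolic and of acylindrically hyperbolic groups are free by \cite{GMO} and \cite{MS}, and Peterson and Thom \cite{PT} find free subgroups in torsion-free groups with $\bb>0$ which satisfy a form of the Atiyah conjecture.

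In general, a group with $\bb>0$ need not have proper subgroups of finite index, nor free subgroups. We show that the positivity of $\bb$ alone makes its random subgroups almost free.

Given a finitely generated group $G$, fix a symmetric probability measure $\mu$ whose support $S$ is finite, contains $1$, and generates $G$. A \textbf{random element of length $n$} is one with law $\mu^{*n}$. An event holds \textbf{with high probability} if its probability tends to $1$ as $L\to\infty$.

\begin{theorem}\label{RandomThm}
Let $G$ be a finitely generated group with $\bb(G)>0$, let $k\geq 1$ and $\epsilon>0$, and let $H$ be generated by $k$ independent random elements of length $2L$. Then $[G:H]=\infty$ with high probability. If $G$ has no nontrivial finite normal subgroup, then with high probability we also have
\begin{equation}
k-1-\epsilon\leq\bb(H)\leq k-1.
\end{equation}
\end{theorem}

Iterating a relative form of this result gives a large supply of subgroups.

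\begin{theorem}\label{ManyThm}
Every countable group $G$ with $\bb(G)>0$ has $2^{\aleph_0}$ subgroups $K$ with $\bb(K)=\infty$.
\end{theorem}

Hence $\bb$ vanishes for every group with only countably many subgroups. This covers all Noetherian groups, and in particular all Tarski monsters (infinite nonabelian groups whose proper subgroups are cyclic), whatever the orders of their elements. We are not aware of an earlier result that does so. The hypothesis of these two theorems cannot be weakened to positive rank gradient, since a simple Tarski monster has rank gradient $1$.

Our third result concerns the profinite topology and actions.

\begin{theorem}\label{DenseThm}
Let $G$ be a finitely generated group with $\bb(G)>0$ which has only finitely many maximal subgroups of finite index, as is the case if $G$ is a torsion $p$-group. Then $G$ has a finitely generated, profinitely dense subgroup of infinite index. Consequently, $G$ is not LERF, and it acts primitively on an infinite set.
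\end{theorem}

Infinite finitely generated LERF $p$-groups do exist, see \cite{GW} and \cite{EJ}. Among the groups with $\bb>0$ are:
\begin{enumerate}
\item The torsion groups of Osin \cite{Os}.
\item The residually finite $p$-groups of L\"uck and Osin \cite{LO}.
\item The simple groups of Osin and Thom \cite{OT}.
\item All finitely presented groups of deficiency at least $2$.
\end{enumerate}

All three theorems come from one statement. Let $A\leq G$ and $a_1,\dots,a_k\in G$, and put $H=\langle A,a_1,\dots,a_k\rangle$. We call $a_1,\dots,a_k$ \textbf{$\epsilon$-free over $A$} if there are cocycles $c_1,\dots,c_k\colon H\to\ell^2H$ which vanish on $A$ and satisfy
\begin{equation}\label{FreeEq}
\sum_{i,j}\|c_j(a_i)-\one_{i=j}\,\delta_1\|_2^2\leq\epsilon.
\end{equation}
If $H$ is the free product of $A$ and a free group on the $a_i$, the Fox derivatives achieve $\epsilon=0$. We call a pair $(G,A)$ \textbf{admissible} if $A\leq G$ are finitely generated groups, $G$ is nonamenable, all nontrivial conjugacy classes of $G$ are infinite, and some unbounded cocycle $G\to\ell^2G$ vanishes on $A$.

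\begin{theorem}\label{MainThm}
Let $(G,A)$ be admissible, let $k\geq 1$, and let $\epsilon>0$. Then with high probability, $k$ independent random elements of length $2L$ are $\epsilon$-free over $A$.
\end{theorem}

The difficulty is that a relation far longer than $L$ might force $H=G$, and estimates at scale $L$ do not see such a relation. We therefore approximate $H$ by random connected subsets of it. A dimension count, akin to Gaboriau's inequality between cost and $\bb$ in \cite{Ga}, shows that such a subset rarely touches itself as long as it is sparse in $G$. We enlarge the subsets by a Poisson version of the thinning and union procedure of Hutchcroft and Pete \cite{HP}, and keep them sparse by intersecting independent copies.

\section{Clusters}\label{ClusterSec}

Let $T$ be a finite subset of a countable group $G$. A subset of $G$ is \textbf{connected} if it spans a connected subgraph of the graph with edges $\{v,va\}$, where $v\in G$ and $a\in T$. A \textbf{cluster} is a Borel measure $\nu$ on the nonempty connected subsets $C\subseteq G$, invariant under left translation, with $\nu(1\in C)=1$. The counting measures on the singletons and on the left cosets of $\langle T\rangle$ are examples.

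We write $\PP_\nu$ and $\E_\nu$ for probability and expectation under the restriction of $\nu$ to $\{1\in C\}$, and set
\begin{equation}
\tau(g)=\tau_\nu(g):=\PP_\nu(g\in C),\qquad \partial(\nu):=\max_{a\in T}\,(1-\tau(a)).
\end{equation}
Invariance has the following consequences.

\begin{enumerate}
\item Symmetry: $\nu(g,h\in C)=\tau(g^{-1}h)$, so $\tau(g)=\tau(g^{-1})$.
\item Subadditivity:
\begin{equation}\label{SubaddEq}
1-\tau(gh)\leq(1-\tau(g))+(1-\tau(h)).
\end{equation}
\item Mass transport: let $I(C)\subseteq C\times\{0,\dots,k\}$ depend measurably and equivariantly on $C$. On the algebra of uniformly bounded, measurable, equivariant families of operators $X(C)$ on $\ell^2(I(C))$, the formula
\begin{equation}\label{TraceEq}
\Tr X:=\E_\nu\sum_{i\,:\,(1,i)\in I(C)}\ip{X\delta_{(1,i)}}{\delta_{(1,i)}}
\end{equation}
defines a positive functional with $\Tr XY=\Tr YX$. See \cite[Section 5]{AL}.
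\end{enumerate}

We use two operations on a cluster $\nu$. For the first, sample $(C,C')$ from $\nu\otimes\nu$ and let $\nu^\cap$ be the integral of the counting measure on the connected components of $C\cap C'$. Under $\PP_{\nu^\cap}$ we see the component of $1$ in the intersection of two independent samples of $\PP_\nu$.

For the second, fix $0<\lambda\leq1$, let $\Pi$ be a Poisson process of subsets of $G$ with intensity $\lambda\nu$, and let $\Sigma$ be their union. Let $\nu^+$ be the expected counting measure on the components of $\Sigma$, divided by $\PP(1\in\Sigma)=1-e^{-\lambda}$. Under $\PP_{\nu^+}$ we see the component of $1$ in $\Sigma$, conditioned on $1\in\Sigma$. Both $\nu^\cap$ and $\nu^+$ are clusters.

\begin{proposition}\label{BoundaryProp}
For every cluster $\nu$ we have
\begin{equation}
\tau_{\nu^\cap}\leq\tau_\nu^2,\qquad \partial(\nu^\cap)\leq2\partial(\nu),\qquad \partial(\nu^+)\leq\frac{\partial(\nu)}{1+\lambda/2}.
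\end{equation}
\end{proposition}

\begin{proof}
The first inequality follows from independence. It is an equality on $T$, which gives the second. For $a\in T$, we have $1\in\Sigma$ and $a\notin\Sigma$ exactly when no member of $\Pi$ contains $a$, and some member contains $1$ but not $a$. Hence
\[
1-\tau_{\nu^+}(a)=\frac{e^{-\lambda}\big(1-e^{-\lambda(1-\tau_\nu(a))}\big)}{1-e^{-\lambda}}\leq\frac{\lambda\,\partial(\nu)}{e^\lambda-1}\leq\frac{\partial(\nu)}{1+\lambda/2}.\qedhere
\]
\end{proof}

\section{Random walks}\label{WalkSec}

In this section and the next, $(G,A)$ is admissible and $k$ is fixed. Let $M\subseteq\ell^2G$ be the group von Neumann algebra, with trace $\tr$ and operator norm $\|\cdot\|$. For $x,y\in M$ and $v\in G$ we have $(xy^*)(v)=\ip{x}{vy}$. By Kesten's theorem, $\mu\in M$ has norm $\rho<1$. In particular $\mu^{*n}(g)\leq\rho^n$ for all $g$.

We call a map $z\colon S\to M$ \textbf{centered} if $\sum_x\mu(x)z(x)=0$, and \textbf{finite} if its values lie in $\mathbb{C}G$. Put
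\begin{gather*}
\ip{z}{z'}:=\sum_x\mu(x)\ip{z(x)}{z'(x)},\qquad \|z\|_2^2:=\ip{z}{z},\qquad \|z\|_\infty:=\max_x\|z(x)\|,\\
\Delta_z:=\sum_x\mu(x)z(x)^*z(x),\qquad
\kappa(z,z'):=\min\{\|z\|_2\|z'\|_\infty,\ \|z\|_\infty\|z'\|_2\},
\end{gather*}
so that $\tr(\Delta_z\Delta_{z'})\leq\kappa(z,z')^2$.

Take an unbounded cocycle $c$ which vanishes on $A$, and set
\[
\xi:=(1-\mu)^{-1}\sum_x\mu(x)c(x),\qquad c_0(g):=c(g)+g\xi-\xi.
\]
Then $c_0$ is a nonzero cocycle with $\sum_x\mu(x)c_0(x)=0$. Vectors in $\ell^2G$ are operators affiliated with $M$, so there are projections in $M$, of trace arbitrarily close to $1$, right multiplication by which takes $\xi$ and $c(S)$ into $M$. After multiplying by such a projection and rescaling, we may assume that $\xi\in M$, that $c$ and $c_0$ take values in $M$, and that the centered map $z_0:=c_0|_S$ has $\|z_0\|_2=1$.

Put $\Lambda:=2\|z_0\|_\infty\geq2$. Applying Kaplansky's density theorem and subtracting means, we see that $z_0$ is a $\|\cdot\|_2$-limit of finite centered maps $z$ with $\|z\|_\infty\leq\Lambda$.

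Take $2k$ independent $\mu$-random walks of length $L$ starting at $1$, which we call \textbf{legs}. For legs $p,q$, the equality $p=q$ means that they have the same label. We write $p_i=x_1\cdots x_i$ and $q_j=y_1\cdots y_j$ for their positions. For $0\leq s,t\leq L$ define $f_{p,s,q,t}\in\ell^2G$ by
\begin{equation}\label{ErrorEq}
\ip{c(p_s)}{v\,c(q_t)}=\min(s,t)\,\one_{p=q,\ v=1}+f_{p,s,q,t}(v).
\end{equation}
We refer to the two summands as the \textbf{main term} and the \textbf{error term}. We shall compare the error term with the number of near meetings
\begin{equation}
n^B_{p,s,q}(v):=\big|\{(i,j):0\leq i<s,\ 0\leq j<L,\ v\in p_iBq_j^{-1}\}\big|,
\end{equation}
where $B\subseteq G$ is finite.

For now, let $s,t\leq L$ be deterministic functions of $L$, and understand $o(\cdot)$ in the sense of convergence in probability as $L\to\infty$. For centered $z,z'$ put
\begin{equation}\label{FEq}
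F_{s,t}(z,z'):=\sum_{i=1}^s\sum_{j=1}^tp_{i-1}z(x_i)z'(y_j)^*q_{j-1}^{-1}\ -\ \one_{p=q}\min(s,t)\ip{z}{z'}.
\end{equation}
A crude bound is
\begin{equation}\label{CrudeEq}
\E\|F_{s,t}(z,z')\|_2\leq4L\,\kappa(z,z').
\end{equation}
Indeed, if $Y$ is the sum of $q_{j-1}z'(y_j)$ over $m$ consecutive values of $j$, then $\E\,Y^*Y=m\Delta_{z'}$. For $p\neq q$ this gives $\E\|F_{s,t}\|_2^2=st\tr(\Delta_z\Delta_{z'})$. For $p=q$, the terms with $i>j$, grouped by $i$, are martingale differences, so their sum has mean square norm at most $L^2\tr(\Delta_z\Delta_{z'})$. The same holds for $i<j$. By the triangle inequality, the diagonal and the subtracted scalar contribute at most $L\kappa(z,z')$ each.

\begin{lemma}\label{FiniteLem}
Let $z,z'$ be finite and centered, let $B$ be a finite set containing the supports of all $z(x)z'(y)^*$, and put $F=F_{s,t}(z,z')$. Then:
\begin{enumerate}
\item $\max_v|F(v)|=o(L)$.
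\item $\|F\|_2\leq2\kappa(z,z')\sqrt{st}+o(L)$.
\item For every $\alpha>0$ there is a constant $K$, independent of $s$ and $t$, with
\[
\sum_v\big(|F(v)|^2-Kn^B_{p,s,q}(v)\big)^+\leq\alpha st+o(L^2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $p=q$. We claim that the terms of \eqref{FEq} with $|i-j|\leq\sqrt L$, together with the subtracted scalar, add up to a vector of norm $o(L)$. By the martingale argument above, those with $i\neq j$ contribute mean square norm $O(L^{3/2})$. In the terms with $i=j$, the coefficients of $1$ cancel the scalar up to $o(L)$, by the law of large numbers. What remains of the $i$-th such term is bounded and supported on $p_{i-1}(B\setminus\{1\})p_{i-1}^{-1}$. The probability that the $i$-th and $i'$-th of these sets meet tends to $0$ as $|i-i'|\to\infty$. This is because conjugation by the walk is an irreducible symmetric Markov chain on each nontrivial conjugacy class, and these classes are infinite. The claim follows by expanding the square of the norm.

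It remains to study the part $F_R$ of the double sum in \eqref{FEq} over a set $R$ of pairs $(i,j)$. If $p\neq q$, then $R$ consists of all the pairs. If $p=q$, then $R$ is one of the two sets given by $j-i>\sqrt L$ and by $i-j>\sqrt L$.

Say that $(i,j),(i',j')\in R$ \textbf{collide} if $p_{i-1}Bq_{j-1}^{-1}$ meets $p_{i'-1}Bq_{j'-1}^{-1}$, and call $m=\max(|i-i'|,|j-j'|)$ their \textbf{gap}. A collision means that
\[
p_{i-1}^{-1}p_{i'-1}\in B\,q_{j-1}^{-1}q_{j'-1}B^{-1}.
\]
By the choice of $R$, one of the two increments here contains at least $\min(m,\sqrt L)$ consecutive steps which do not occur in the other. Conditioning on all the remaining steps, we see that a collision has probability at most $|B|^2\rho^{\min(m,\sqrt L)}$. So the number $X_N$ of ordered colliding pairs with gap exceeding $N$ satisfies
\[
\E X_N\leq\alpha_Nst+|B|^2L^4\rho^{\sqrt L},\qquad \alpha_N:=8|B|^2\sum_{m>N}m\rho^m\xrightarrow[N\to\infty]{}0.
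\]

Fix $N$, and consider any sum, over the pairs with gap at most $N$, of bounded terms depending only on the steps of $p$ within $N$ of $i$ and the steps of $q$ within $N$ of $j$. There are $O(L^2)$ terms, each independent of all but $O(L)$ others. The sum thus has variance $O(L^3)$, and differs from its mean by $o(L^2)$. Applying this to $X_N-X_{N'}$ and letting $N'\to\infty$, we get
\begin{equation}\label{CollideEq}
X_N\leq\alpha_Nst+o(L^2).
\end{equation}

Now $\|F_R\|_2^2$ is the sum over $(i,j),(i',j')\in R$ of
\[
\tr\Big(\big[z(x_{i'})^*p_{i'-1}^{-1}p_{i-1}z(x_i)\big]\big[z'(y_j)^*q_{j-1}^{-1}q_{j'-1}z'(y_{j'})\big]\Big).
\]
The terms with gap exceeding $N$ contribute $O(X_N)$, with a constant independent of $N$. In the other terms, the two brackets are independent once $L$ is large, and their means are $\one_{i=i'}\Delta_z$ and $\one_{j=j'}\Delta_{z'}$. These terms therefore contribute $|R|\tr(\Delta_z\Delta_{z'})+o(L^2)$. Letting $N\to\infty$ proves (2).

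Finally, let $n(v)\leq n^B_{p,s,q}(v)$ count the $(i,j)\in R$ with $v\in p_{i-1}Bq_{j-1}^{-1}$. Then $|F_R(v)|=O(n(v))$, and sorting pairs by their gap gives
\[
\sum_v\big(n(v)^2-(2N+1)^2n(v)\big)^+\leq|B|X_N.
\]
With \eqref{CollideEq} and a large $N$, this proves (3). It also shows that $n(v)^2\leq(2N+1)^4+2|B|X_N$ for all $v$ and $N$, which proves (1).
\end{proof}

Put $K_0:=25\Lambda^4$. In the next statement it is essential that $K$ and $B$ do not depend on $\gamma$ and $\eta$.

\begin{proposition}\label{WalkProp}
For every $\alpha>0$ there are a constant $K$ and a finite set $B\subseteq G$ with the following property. Let $0<\gamma,\eta<\frac12$, put $\ell=\lceil\gamma L\rceil$, and let $\mathcal G$ consist of $L$ and the multiples of $\ell$ in $[1,L]$. Then there is a finite symmetric set $B'\ni1$, independent of $L$, such that with high probability all legs $p,q$ satisfy
\begin{align}
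|f_{p,s,q,t}(v)|&\leq\eta L &&(v\in G,\ 0\leq s,t\leq L),\label{SupEq}\\
\|f_{p,s,q,t}\|_2^2&\leq K_0st &&(s,t\in\mathcal G),\label{NormEq}\\
\sum_v\big(|f_{p,s,q,L}(v)|^2-Kn^B_{p,s,q}(v)\big)^+&\leq\alpha sL &&(s\in\mathcal G),\label{DomEq}\\
\sum_{v\notin V\cup\{1\}}|f_{p,L,q,L}(v)|^2&\leq K_0\gamma^2L^2.\label{SuppEq}
\end{align}
Here $V$ is the union of the sets $p_iB'q_j^{-1}$ over all legs $p,q$ and all $0\leq i,j<L$ with $\max(i,j)\geq\ell$.
\end{proposition}

\begin{proof}
Write $f=f_{p,s,q,t}$ and $F=F_{s,t}$, and let $z,z'$ be finite centered maps with $\|z\|_\infty,\|z'\|_\infty\leq\Lambda$. Since $c(p_s)$ differs from $\sum_{i\leq s}p_{i-1}z_0(x_i)$ by an operator of bounded norm, sesquilinearity and \eqref{CrudeEq} give
\[
\E\|f-F(z',z')\|_2\leq8\Lambda L\|z_0-z'\|_2+O(\sqrt L).
\]
By Lemma \ref{FiniteLem}(2), we also have
\[
\|F(z',z')-F(z,z)\|_2\leq4\Lambda\|z'-z\|_2\sqrt{st}+o(L).
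\]
Letting $z'\to z_0$, we obtain
\begin{equation}\label{ApproxEq}
\|f-F(z,z)\|_2\leq4\Lambda\|z_0-z\|_2\sqrt{st}+o(L).
\end{equation}

The set $\mathcal G$ has boundedly many elements, all at least $\gamma L$. So taking $z=0$ gives \eqref{NormEq}. For \eqref{DomEq}, take $z$ with $32\Lambda^2\|z_0-z\|_2^2\leq\alpha/4$, use the pointwise bound $|f|^2\leq2|F(z,z)|^2+2|f-F(z,z)|^2$, and apply Lemma \ref{FiniteLem}(3) with $\alpha/4$. This determines $K$ and $B$.

For \eqref{SuppEq}, take $z$ with $\|z_0-z\|_2\leq\gamma$, and let $B'$ contain the supports of all $z(x)z(y)^*$. Outside $V\cup\{1\}$ the functions $F_{L,L}(z,z)$ and $F_{\ell,\ell}(z,z)$ agree. Hence the norm of $f_{p,L,q,L}$ there is at most
\[
4\Lambda\gamma L+2\Lambda^2\ell+o(L)\leq4\Lambda^2\gamma L+o(L).
\]

Lastly, Lemma \ref{FiniteLem}(1) and \eqref{ApproxEq} with $z\to z_0$ give $\max_v|f(v)|=o(L)$. For any fixed $m$, this holds simultaneously for all multiples $s,t$ of $\lceil L/m\rceil$. The sequence $c_0(p_s)$ is a Hilbert space martingale with bounded increments. By the Burkholder and Doob inequalities for fourth moments, the probability that it moves by more than $m^{-1/8}\sqrt L$ within one of the $m$ intervals so obtained is $O(m^{-1/2})$. As $m$ is arbitrary and $c-c_0$ is bounded, \eqref{SupEq} follows.
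\end{proof}

\section{Random subgroups}\label{MainSec}

Group the legs into $k$ pairs $(p^i,q^i)$, and put $a_i:=p^i_L(q^i_L)^{-1}$. These are independent random elements of length $2L$. Set
\begin{equation}\label{EdgeEq}
e_i:=\frac{c(a_i)}{\sqrt{2L}}=\frac{c(p^i_L)-a_ic(q^i_L)}{\sqrt{2L}},\qquad \mathcal O:=\{1,a_1^{\pm1},\dots,a_k^{\pm1}\}.
\end{equation}
We consider clusters for the set $T$ consisting of $a_1,\dots,a_k$ and a finite generating set of $A$.

The constants are chosen in the following order. First put
\begin{equation}\label{AlphaEq}
K_1:=81\big(1+\sqrt{K_0}\big)^2,\qquad \alpha:=\frac{1}{10^6k^2K_1},
\end{equation}
take $K,B$ from Proposition \ref{WalkProp}, and put $K_2:=K|B|$. Next, given $0<\delta<1$, choose $\gamma,\eta$ with
\begin{equation}\label{DeltaEq}
\eta\leq\gamma/100,\qquad 100k^3(K_0\gamma^2+\eta)\leq\delta.
\end{equation}
Finally, let $L$ be large, and fix legs satisfying \eqref{SupEq}--\eqref{SuppEq}. From now on, the only randomness is that of the clusters.

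We attach three numbers to a cluster $\nu$. The first measures how densely the legs issuing from $C$ cover $G$. For $g\in G$ let
\[
u(C,g):=\frac1L\big|\{(q,j):q\text{ a leg},\ 0\leq j<L,\ g\in Cq_j\}\big|.
\]
Then $\int u(C,g)\,d\nu=2k$, and we define, independently of $g$,
\begin{equation}\label{PhiEq}
\varphi(\nu):=\int u(C,g)^2\,d\nu=\frac1{L^2}\sum_{p,q}\ \sum_{0\leq i,j<L}\tau(p_iq_j^{-1}).
\end{equation}
Call a term of this sum \textbf{exceptional} if $\max(i,j)<\ell$ or $p_iq_j^{-1}\in\mathcal O$. By \eqref{SupEq}, $q_j=q_{j'}$ implies $|j-j'|\leq4\eta L$. So for large $L$, the number of exceptional terms is at most
\begin{equation}\label{ExceptEq}
4k^2\big(\ell^2+(2k+1)L(4\eta L+1)\big)\leq\delta L^2.
\end{equation}

The second number measures how likely a given point of a leg is to be touched by another leg. For a leg $p$ and $\ell\leq s<L$, let
\[
W_{p,s}:=\Big(\bigcup_q\ \bigcup_{j\leq s}p_sB'q_j^{-1}\Big)\setminus\mathcal O,
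\qquad w(\nu):=\max_{p,s}\ \PP_\nu(C\cap W_{p,s}\neq\emptyset).
\]
If $v\in V\setminus\mathcal O$, then $v$ or $v^{-1}$ lies in some $W_{p,s}$. Therefore
\begin{equation}\label{TauEq}
\tau(v)\leq w(\nu)\qquad(v\in V\setminus\mathcal O).
\end{equation}

For the third number, let $\mathcal E=\mathcal E(C):=\{(v,i):v,va_i\in C\}$. We measure the failure of the vectors $ve_i$, for $(v,i)\in\mathcal E$, to be orthonormal by
\begin{equation}
\beta(\nu):=\E_\nu\sum_{(1,i)\in\mathcal E}\ \sum_{(v,j)\in\mathcal E}\big|\ip{e_i}{ve_j}-\one_{v=1,\ i=j}\big|^2.
\end{equation}

\begin{lemma}\label{KeyLem}
There is a constant $K_3\geq1$, independent of $\delta$, $L$ and the legs, such that every cluster $\nu$ satisfies
\begin{equation}
\max\{w(\nu),\beta(\nu)\}\leq K_3(\delta+\varphi(\nu)).
\end{equation}
\end{lemma}

\begin{proof}
We drop $\nu$ from the notation, and begin by bounding $\beta$. Expand $\ip{e_i}{ve_j}$ by \eqref{EdgeEq} and \eqref{ErrorEq}. The main terms add up to $\one_{v=1,\ i=j}$. There are four error terms, each evaluated at $h^{-1}h'$ for some $h\in\{1,a_i\}$ and $h'\in\{v,va_j\}$, and these points lie in $C$. Hence
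\[
\beta\leq\frac1{L^2}\sum_{p,q}\sum_v\tau(v)|f_{p,L,q,L}(v)|^2.
\]
By \eqref{SupEq}, \eqref{SuppEq} and \eqref{DeltaEq}, the elements $v$ outside $V\setminus\mathcal O$ contribute at most $\delta$. For the others we use \eqref{DomEq}, \eqref{TauEq}, and
\[
\frac1{L^2}\sum_{p,q}\sum_v\tau(v)n^B_{p,L,q}(v)=\sum_{b\in B}\int u(C,1)u(C,b)\,d\nu\leq|B|\varphi.
\]
The result is
\begin{equation}\label{BetaEq}
\beta\leq\delta+4k^2\alpha w+K_2\varphi.
\end{equation}

We turn to $w$. Choose $p,s$ such that the event $\mathcal A=\{C\cap W_{p,s}\neq\emptyset\}$ has probability $w$. Let $\bar p$ be the leg paired with $p$, and put $a:=p_L\bar p_L^{-1}\in\mathcal O$. Let $r$ be the largest multiple of $\ell$ with $r\leq s$, so that $r\geq s/2$ and $r\geq\gamma L$. Consider the vector
\begin{equation}\label{ThetaEq}
\theta:=\frac1{\sqrt r}\Big(c(p_r)-\frac r{2L}c(p_L)+\frac r{2L}\,a\,c(\bar p_L)\Big).
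\end{equation}
It is a combination, with coefficients of modulus at most $1$, of three vectors $h\,c(p'_t)/\sqrt t$, where $(h,p',t)$ is $(1,p,r)$, $(1,p,L)$ or $(a,\bar p,L)$. So by \eqref{NormEq},
\begin{equation}\label{BesselEq}
\sum_{v\in G}|\ip{\theta}{v\theta}|^2\leq K_1.
\end{equation}
Let $P=P(C)$ be the projection onto the closed span of the vectors $ve_i$ with $(v,i)\in\mathcal E$. We shall see that on $\mathcal A$ the vector $P\theta$ is large, although $\theta$ is nearly orthogonal to these vectors.

On $\mathcal A$, take $v=p_sbq_j^{-1}\in C\cap W_{p,s}$, with $b\in B'$ and $j\leq s$. Since $C$ is connected and $c$ vanishes on $A$, the cocycle identity along a path from $1$ to $v$ in $C$ gives $Pc(v)=c(v)$. On the other hand,
\[
c(v)=c(p_s)+p_sc(b)-vc(q_j).
\]
As $v\notin\{1,a\}$, we get from \eqref{SupEq} and \eqref{DeltaEq} that, for large $L$,
\begin{gather*}
\sqrt r\,|\ip{\theta}{c(v)}|\geq r-\frac{rs}{2L}-4\eta L-O(\sqrt L)\geq\frac r3,\\
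\|c(v)\|_2^2\leq s+j+4\eta L+O(\sqrt L)\leq5r.
\end{gather*}
It follows that
\begin{equation}\label{LargeEq}
\|P\theta\|_2^2\geq\frac1{45}\quad\text{on }\mathcal A.
\end{equation}

Define $J\colon\ell^2(\mathcal E)\to\ell^2G$ by $J\delta_{(v,i)}=ve_i$. It is bounded uniformly in $C$, since $e_i\in M$. In the expansion of $\ip{\theta}{ve_i}$, main terms occur only for the edge between $1$ and $a$ formed by $p$ and $\bar p$. There they cancel, as $r-\frac r{2L}\cdot2L=0$. Six error terms remain. Summing over the three triples $(h,p',t)$ and using \eqref{DomEq}, we get
\begin{align*}
\|J^*\theta\|_2^2&\leq3\sum_{(h,p',t)}\frac1{tL}\sum_q\sum_{v\in C}|f_{p',t,q,L}(h^{-1}v)|^2\\
&\leq3\sum_{(h,p',t)}\Big(2k\alpha+\frac Kt\sum_{0\leq i<t}\ \sum_{b\in B}u(C,hp'_ib)\Big).
\end{align*}
By Cauchy--Schwarz, $\E[\one_{\mathcal A}\,u(C,g)]\leq\sqrt{w\varphi}$ for every $g\in G$. Therefore
\begin{equation}\label{SmallEq}
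\E\big[\one_{\mathcal A}\|J^*\theta\|_2^2\big]\leq18k\alpha w+9K_2\sqrt{w\varphi}.
\end{equation}

To compare \eqref{LargeEq} with \eqref{SmallEq}, let $J=U|J|$ be the polar decomposition, so that $P=UU^*$. Let $Q$ be the spectral projection of $J^*J$ for $[0,\frac12)$. Then
\begin{equation}\label{SplitEq}
\|P\theta\|_2^2=\|U^*\theta\|_2^2\leq2\|J^*\theta\|_2^2+\|QU^*\theta\|_2^2.
\end{equation}
Put $D:=\{v\in C:C\cap vW_{p,s}\neq\emptyset\}$, define $\Theta\colon\ell^2(D)\to\ell^2G$ by $\Theta\delta_v=v\theta$, and let $Y:=U^*\Theta$. We use the trace \eqref{TraceEq} with $I=(D\times\{0\})\cup\mathcal E$. We have
\[
\Tr Q\leq4\Tr\big((J^*J-1)^2\big)=4\beta.
\]
Since $0\leq Y^*Y\leq\Theta^*\Theta$, the bound \eqref{BesselEq} gives
\[
\Tr\big((YY^*)^2\big)=\Tr\big((Y^*Y)^2\big)\leq\Tr\big((\Theta^*\Theta)^2\big)\leq K_1w.
\]
So by the Cauchy--Schwarz inequality for the trace,
\begin{equation}\label{TailEq}
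\E\big[\one_{\mathcal A}\|QU^*\theta\|_2^2\big]=\Tr(Y^*QY)=\Tr(QYY^*)\leq2\sqrt{K_1\beta w}.
\end{equation}

Combining \eqref{LargeEq}--\eqref{TailEq}, we find that
\[
\frac w{45}\leq36k\alpha w+18K_2\sqrt{w\varphi}+2\sqrt{K_1\beta w}.
\]
As $36k\alpha\leq1/90$, this implies
\[
w\leq2\cdot1620^2K_2^2\varphi+2\cdot180^2K_1\beta.
\]
Substitute \eqref{BetaEq}. By \eqref{AlphaEq}, the resulting coefficient of $w$ on the right is at most $\frac12$. This gives the required bound on $w$, and then \eqref{BetaEq} gives the bound on $\beta$.
\end{proof}

We can now control the two operations of Section \ref{ClusterSec}. Put
\begin{equation}\label{LambdaEq}
\psi(\nu):=\delta+\varphi(\nu),\qquad \lambda:=\frac1{24k^2K_3}.
\end{equation}

\begin{lemma}\label{StepLem}
For every cluster $\nu$ we have
\begin{equation}
\psi(\nu^\cap)\leq2\delta+K_3\psi(\nu)^2,\qquad \psi(\nu^+)\leq10\psi(\nu).
\end{equation}
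\end{lemma}

\begin{proof}
In a nonexceptional term of \eqref{PhiEq}, the element $v=p_iq_j^{-1}$ lies in $V\setminus\mathcal O$, so $\tau_{\nu^\cap}(v)\leq\tau_\nu(v)^2\leq w(\nu)\tau_\nu(v)$. By \eqref{ExceptEq}, $\varphi(\nu^\cap)\leq\delta+w(\nu)\varphi(\nu)$, and Lemma \ref{KeyLem} gives the first inequality.

For the second, write $\varphi=\varphi(\nu)$ and $w^+=w(\nu^+)$. The sum in \eqref{PhiEq} is symmetric in $(p,i)$ and $(q,j)$, and a nonexceptional term with $j\leq i$ has $p_iq_j^{-1}\in W_{p,i}$. Hence
\begin{equation}\label{MergeEq}
\varphi(\nu^+)\leq\delta+\frac2L\sum_p\ \sum_{\ell\leq i<L}\E_{\nu^+}\big[\one_{C\cap W_{p,i}\neq\emptyset}\ u(C,p_i)\big].
\end{equation}
Here $C\subseteq\Sigma$, so $u(C,p_i)\leq Z_0+Z_1$, where $Z_0$ is the sum of $u(C',p_i)$ over the sets $C'\in\Pi$ containing $1$, and $Z_1$ is the sum over the other members of $\Pi$. We have
\[
\E[Z_0\mid1\in\Sigma]=\frac{\lambda}{1-e^{-\lambda}}\,\E_\nu u(C,p_i)\leq2\,\E_\nu u(C,p_i).
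\]
Since $\frac1L\sum_p\sum_{i<L}\E_\nu u(C,p_i)=\varphi$, the variables $Z_0$ contribute at most $4\varphi$ to \eqref{MergeEq}.

The Poisson sum $Z_1$ is independent of the event $1\in\Sigma$. Its mean is at most $2k\lambda$, and its variance is at most $\lambda\varphi$. Thus its integral over an event of probability at most $w^+$ does not exceed $2k\lambda w^++\sqrt{\lambda\varphi w^+}$. Altogether,
\[
\varphi(\nu^+)\leq\delta+4\varphi+4k\big(2k\lambda w^++\sqrt{\lambda\varphi w^+}\big)\leq\delta+5\varphi+12k^2\lambda w^+.
\]
By \eqref{LambdaEq} and Lemma \ref{KeyLem} applied to $\nu^+$, the last term is at most $\frac12\psi(\nu^+)$, which is finite. Hence $\psi(\nu^+)\leq4\delta+10\varphi\leq10\psi(\nu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Choose $m$ with $(1+\lambda/2)^m\geq4$. Neither $m$ nor $K_3$ depends on $\delta$, so we may take $\delta$ so small that $\zeta:=4\cdot10^m\delta$ satisfies
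\[
K_3\zeta^2\leq2\delta,\qquad K_3\zeta\leq\epsilon.
\]
With high probability the legs satisfy \eqref{SupEq}--\eqref{SuppEq}, and we assume that they do.

Let $\nu_0$ be the counting measure on the singletons. Obtain $\nu_{n+1}$ from $\nu_n$ by applying $\nu\mapsto\nu^\cap$ once, and then $\nu\mapsto\nu^+$ a total of $m$ times. Proposition \ref{BoundaryProp} gives $\partial(\nu_n)\leq2^{-n}$. We claim that $\psi(\nu_n)\leq\zeta$ for all $n$. Indeed, $\psi(\nu_0)\leq2\delta$ by \eqref{ExceptEq}, and if $\psi(\nu_n)\leq\zeta$, then Lemma \ref{StepLem} gives
\[
\psi(\nu_{n+1})\leq10^m(2\delta+K_3\zeta^2)\leq\zeta.
\]

Let $\nu_H$ be the counting measure on the left cosets of $H=\langle T\rangle$. By \eqref{SubaddEq}, $\tau_{\nu_n}(h)\to1$ for every $h\in H$, so \eqref{PhiEq} shows that $\psi(\nu_H)\leq\zeta$. Lemma \ref{KeyLem} now yields
\begin{equation}\label{FinalEq}
\sum_{i,j}\sum_{v\in H}\big|\ip{e_i}{ve_j}-\one_{v=1,\ i=j}\big|^2=\beta(\nu_H)\leq\epsilon.
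\end{equation}
For $h\in H$, let $c_j(h)\in\ell^2H$ be the restriction to $H$ of the function $c(h)e_j^*/\sqrt{2L}$. Then $c_j$ is a cocycle vanishing on $A$, and $c_j(a_i)(v)=\ip{e_i}{ve_j}$. Thus \eqref{FinalEq} is the required inequality \eqref{FreeEq}.
\end{proof}

\section{Corollaries}

We use the following standard facts, for which see \cite{CG} and \cite[Chapters 6 and 7]{Lu}. A countable group with $\bb>0$ is nonamenable, has no infinite amenable normal subgroup, and has a finitely generated subgroup with $\bb>0$. If $N\lhd G$ is finite, then $\bb(G/N)=|N|\bb(G)$.

In particular, if $\bb(G)>0$, then the union $FC(G)$ of the finite conjugacy classes of $G$, being an amenable normal subgroup, is finite. If $G$ is also finitely generated, it follows that $(G/FC(G),1)$ is admissible.

\begin{lemma}\label{DimLem}
Let $a_1,\dots,a_k$ be $\epsilon$-free over $A$, and let $H=\langle A,a_1,\dots,a_k\rangle$.
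\begin{enumerate}
\item Every subfamily of $a_1,\dots,a_k$ is $\epsilon$-free over $A$.
\item If $K\leq H$ contains $m$ of the $a_i$, then $\bb(K)\geq m-1-\epsilon$.
\item The cocycles $H\to\ell^2H$ vanishing on $A$ and on $m$ given elements among the $a_i$ form a space of dimension at least $k-m-\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Restricting both the argument and the values of a cocycle on $H$ to a subgroup $K$ gives a cocycle on $K$. This does not increase the terms of \eqref{FreeEq}, which proves (1).

The dimension of a closed right-invariant subspace $Z\subseteq(\ell^2K)^m$ is $m$ minus the sum of the squared distances from $Z$ of the $m$ standard basis vectors. Take $Z$ to be the closure of the set of values of cocycles on $K$ at the $m$ given elements. By \eqref{FreeEq}, $\dim_KZ\geq m-\epsilon$. The coboundaries have dimension at most $1$, so (2) follows.

In the same way, the cocycles on $H$ vanishing on $A$ form a closed subspace of $(\ell^2H)^k$ of dimension at least $k-\epsilon$. Setting $m$ coordinates to zero lowers the dimension by at most $m$, which gives (3).
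\end{proof}

\begin{proof}[Proof of Theorem \ref{RandomThm}]
Passing to $G/FC(G)$ for the first assertion, we may assume in both that $(G,1)$ is admissible. We may also assume that $\epsilon<1$. Add two independent random elements of length $2L$ to the generators of $H$, and let $H'$ be the group generated by all $k+2$. By Theorem \ref{MainThm}, these elements are $\epsilon$-free over $1$ with high probability. Then $\bb(H)\geq k-1-\epsilon$ by Lemma \ref{DimLem}(2), while $\bb(H)\leq k-1$ holds for every $k$-generated group.

By Lemma \ref{DimLem}(3), the cocycles on $H'$ vanishing on $H$ form a space of dimension greater than $1$, so one of them is unbounded. It is constant on each left coset of $H$, and hence $[H':H]=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ManyThm}]
We first show how an admissible pair $(\Gamma,A)$ and an integer $k\geq4$ give rise to two new admissible pairs. By Theorem \ref{MainThm}, there are $a_1,\dots,a_k\in\Gamma$ which are $\frac13$-free over $A$. For $i=1,2$ put
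\[
\Gamma_i:=\langle A,\ a_j:j\neq i\rangle,\qquad A_i:=\langle A,\ a_j:j\neq i,k\rangle.
\]
By Lemma \ref{DimLem}(2), every group $K$ with $A_i\leq K\leq\Gamma_i$ satisfies
\begin{equation}\label{BetweenEq}
\bb(K)\geq k-3-\tfrac13>0.
\end{equation}
So $A_i$ is infinite, $\Gamma_i$ is nonamenable, and $N:=FC(\Gamma_i)$ is finite. By parts (1) and (3) of the lemma, the space $Z$ of cocycles on $\Gamma_i$ vanishing on $A_i$ has dimension at least $\frac23$. No nonzero member of $Z$ is a coboundary, because an infinite subgroup fixes no nonzero vector in $\ell^2\Gamma_i$.

Let $c\in Z$ and $n\in N$. The vector $c(n)$ is fixed by the centralizer of $n$ in $A_i$, which is infinite, so $c(n)=0$. As $N$ is normal, all values of $c$ are then fixed by $N$. Evaluation at $a_k$ therefore embeds $Z$ in a space of dimension $1/|N|$, which forces $N=1$. Thus $(\Gamma_i,A_i)$ is admissible.

Moreover, $A_1\not\leq\Gamma_2$. Otherwise $a_2\in\Gamma_2$, so the cocycles on $\langle A,a_1,\dots,a_k\rangle$ vanishing on $A$ would be determined by $k-1$ of their values. This contradicts Lemma \ref{DimLem}(3) with $m=0$.

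Now replace $G$ by a finitely generated subgroup with $\bb>0$, and then by its quotient by the finite group $FC(G)$. It suffices to treat the new group, for which $(G,1)$ is admissible. Iterate the construction starting from this pair, taking $k=n+4$ at depth $n$. Each branch $\omega$ of the resulting binary tree gives an ascending sequence of groups $A$, contained in every term of a descending sequence of groups $\Gamma$. Let $K_\omega$ be the union of the former. Then $\bb(K_\omega)=\infty$ by \eqref{BetweenEq}. At the vertex where two branches part, one of the two unions contains $A_1$ and the other lies in $\Gamma_2$. Hence the groups $K_\omega$ are pairwise distinct.
\end{proof}

\begin{proof}[Proof of Theorem \ref{DenseThm}]
In a finitely generated torsion $p$-group, the maximal subgroups of finite index have index $p$, so there are indeed finitely many of them.

Let $N$ be the intersection of the maximal subgroups of finite index in $G$. It is normal and of finite index. The random walk equidistributes in $G/N$, so $d(G)$ independent random elements of length $2L$ generate $G/N$ with probability bounded away from $0$ as $L\to\infty$. By Theorem \ref{RandomThm}, there is thus a finitely generated subgroup $H$ of infinite index with $HN=G$.

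No proper subgroup of finite index contains $H$. So $H$ is profinitely dense, and $G$ is not LERF. Since $G$ is finitely generated, $H$ lies in a maximal subgroup, which must have infinite index. The action of $G$ on its cosets is primitive.
\end{proof}

\end{document}
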